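\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\newcommand{\F}{\mathbb{F}}
\newcommand{\git}{/\!\!/}

\title{Density of Products of Conjugacy Classes\\ and the Deligne--Simpson Problem in Algebraic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $C_1,\dots,C_m$ be conjugacy classes of a semisimple algebraic group $G$ in any characteristic. We give a necessary and sufficient condition, in terms of dimensions alone, for $C_1\cdots C_m$ to be dense in $G$. We then solve, for every $G$, the case of the Deligne--Simpson problem which Simpson solved for $\SL_n(\mathbb C)$: one class is regular and the eigenvalues are generic. With no assumption on eigenvalues, we determine which regular semisimple elements lie in $C_1\cdots C_m$. Finally, we determine when elements of the given classes can generate a dense subgroup. The existence results come from counting solutions in finite groups of Lie type and sorting the terms of a character sum by Levi subgroups.
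\end{abstract}

\section{Introduction}

Throughout, $G$ is a connected semisimple group of rank $r$ over an algebraically closed field $k$, and $T$ is a maximal torus. We fix conjugacy classes $C_1,\dots,C_m$ of $G$, put $\Omega=C_1\times\dots\times C_m$, and let $\mu:\Omega\to G$ be the product map. A tuple is \textbf{irreducible} if no proper parabolic subgroup contains all its entries. The Deligne--Simpson problem asks, for one more class $C_0$, whether
\begin{equation}\label{eq:DS}
x_0x_1\cdots x_m=1,\qquad x_i\in C_i,
\end{equation}
has a solution, and whether it has an irreducible one. The problem has been studied mostly for matrices and is open for general $G$. We treat the case where $C_0$ is regular, meaning that its elements have centralizers of dimension $r$. The other classes are arbitrary.

This section contains the statements. Earlier work is discussed in the next one.

For a closed subgroup $H$, write $(G/H)_x$ for the fixed points of $x$ on $G/H$. Choose $x_i\in C_i$ and define the \textbf{excess} of $H$ by
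$$e(H)=\sum_{i=1}^m\codim (G/H)_{x_i}-\dim G/H .$$
The excess is $\infty$ if one of the fixed point sets is empty. Each term of the sum depends on a single class.

\begin{theorem}[Density Criterion]\label{density}
The following are equivalent:
\begin{enumerate}
\item $C_1\cdots C_m$ is dense in $G$.
\item $\Omega$ contains an irreducible tuple.
\item $e(P)>0$ for every maximal parabolic subgroup $P$.
\item $\sum\dim(\overline{C_i}\cap L)-\dim L<\sum\dim C_i-\dim G$ for every Levi subgroup $L\ne G$.
\item Every semisimple element of $G$ is the semisimple part of an element of $C_1\cdots C_m$.
\end{enumerate}
\end{theorem}

Condition (iii) consists of $r$ inequalities. By (v), a dense product of classes contains every regular semisimple element.

\paragraph{The Deligne--Simpson problem.}
The first application describes the semisimple parts in any product of classes, dense or not. We write $H'$ for the derived group of $H$. A parabolic subgroup $P\ge T$ is written $P=LU_P$, with Levi factor $L\ge T$ and unipotent radical $U_P$.

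\begin{theorem}\label{eigenvalues}
An element $t\in T$ is the semisimple part of an element of $C_1\cdots C_m$ if and only if there are a parabolic subgroup $P\ge T$, possibly equal to $G$, and conjugacy classes $D_1,\dots,D_m$ of $L$ such that:
\begin{enumerate}
\item $D_iU_P$ meets $C_i$ for each $i$;
\item $D_1\cdots D_m\subseteq tL'$;
\item $\sum\codim (L/Q)_{d_i}>\dim L/Q$ for every maximal parabolic subgroup $Q$ of $L$, where $d_i\in D_i$.
\end{enumerate}
\end{theorem}

This decides the solvability of \eqref{eq:DS} whenever $C_0$ is regular semisimple. For irreducible solutions we refine the excess. Given $t\in T$ and a parabolic $P\ge T$, put
$$\Omega_P(t)=\{x\in\Omega\cap P^m\mid \mu(x)\in tP'\},\qquad
e(P,t)=\dim\Omega-\dim G/P-\dim\Omega_P(t),$$
with $e(P,t)=\infty$ if $\Omega_P(t)$ is empty.

\begin{theorem}\label{irreducible}
Let $C_0$ be regular, and let $t\in T$ be the semisimple part of an element of $C_0^{-1}$. Suppose that $e(P,t)>\dim Z(L)$ for every proper parabolic subgroup $P\ge T$. Then \eqref{eq:DS} has an irreducible solution if and only if $e(P)>0$ for every maximal parabolic subgroup $P$.
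\end{theorem}

As usual, $(C_0,\dots,C_m)$ is called \textbf{generic} if there are no proper parabolic $P$ and elements $x_i\in C_i\cap P$ with $x_0\cdots x_m\in P'$. In that case every solution of \eqref{eq:DS} is irreducible.

\begin{cor}[Simpson's theorem for all types]\label{simpson}
Let $(C_0,\dots,C_m)$ be generic with $C_0$ regular. Then \eqref{eq:DS} has a solution if and only if
$$\sum_{i=1}^m\codim (G/P)_{x_i}>\dim G/P\qquad(x_i\in C_i)$$
for every maximal parabolic subgroup $P$.
\end{cor}

\paragraph{Topological generation.}
The second application settles the question of which tuples of classes can generate a dense subgroup.

\begin{theorem}\label{generation}
Suppose that $k$ is not algebraic over a finite field. The following are equivalent:
\begin{enumerate}
\item Some tuple in $\Omega$ generates a Zariski dense subgroup of $G$.
\item $e(H)>0$ for every proper closed subgroup $H$ which is parabolic or reductive (not necessarily connected).
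\item $e(H)>0$ for each of the finitely many maximal closed subgroups $H$ containing $T$.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not solve the whole Deligne--Simpson problem. Tuples with no regular class are not treated, and irreducibility is left undecided when the hypothesis on $t$ in Theorem \ref{irreducible} fails. That hypothesis cannot be omitted. For two nontrivial unipotent classes of $\SL_2$ and a Borel subgroup $B$ we have $e(B)=e(B,1)=1$, and every pair whose product has trace $2$ is reducible.
\end{remark}

\section{Some History of the Two Problems}

\paragraph{Products of matrices.}
Simpson \cite{simpson} considered generic classes in $\SL_n(\mathbb C)$, one of which has distinct eigenvalues. Let $r_i$ be the least rank of $x_i-a$ for $x_i\in C_i$ and scalars $a$. He proved that \eqref{eq:DS} is solvable exactly when $\sum_{i\ge0}\dim C_i\ge 2n^2-2$ and $\sum_{i\ne j}r_i\ge n$ for every $j$. The inequality of Corollary \ref{simpson} for projective space is $r_1+\dots+r_m\ge n$. Kostov removed the assumption of distinct eigenvalues; see \cite{kostov}.

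For arbitrary classes in $\GL_n(\mathbb C)$, Crawley-Boevey \cite{CB} decided solvability in the closures of the classes and conjectured a criterion for irreducible solutions. Its sufficiency was proved in \cite{CBS}. Its necessity was proved recently by Crawley-Boevey and Hubery \cite{CBH} and by Shu \cite{shu}, and again by Hennecart \cite{hennecart}. These answers are phrased in terms of quivers or middle convolution, which have no known counterpart for general $G$.

\paragraph{Other groups.}
Hennecart \cite{hennecart} poses the problem for reductive groups as a direction for further work. The closest results are point counts. Giannini, Kamgarpour, Nam and Whitbread \cite{GKNW} count solutions when the classes are generic and all of them are strongly regular, assuming connected center and very good characteristic. Kamgarpour, Nam and Pusk\'as \cite{KNP} allow regular unipotent classes as well. In Su's work on generic character varieties with arbitrary classes \cite{su}, nonemptiness is a hypothesis. Corollary \ref{simpson} decides nonemptiness in genus zero as soon as one class is regular. A different problem, concerning connections with an irregular singularity, is solved by point counting in \cite{KW}.

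Density of products of classes was studied by Gordeev \cite{gordeev}. In characteristic $0$, the equivalence of (i) and (ii) in Theorem \ref{density} is a familiar tangent space calculation, and we do not claim it as new.

\paragraph{Generation by conjugacy classes.}
Gerhardt \cite{gerhardt} determined when classes of $\SL_n$ can generate a dense subgroup. Burness, Gerhardt and Guralnick \cite{BGG2} did so for symplectic and orthogonal groups, for elements of prime order modulo the center. For exceptional groups they showed that five noncentral classes always suffice \cite{BGG1}. Their tool is the inequality $e(H)>0$, imposed on all maximal subgroups of positive dimension and used as a sufficient condition. Burness \cite{burness} then settled the case of unipotent classes of order $p$ in exceptional groups. Theorem \ref{generation} shows that the inequality is also necessary, for all classes in all types, and that only subgroups of maximal rank need be tested.

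\paragraph{The method.}
Our approach comes from Duckworth's dimension criterion for double cosets \cite{duckworth}. He passes to finite groups by model theory, writes the required count in terms of characters induced from a parabolic subgroup, and collects the terms which belong to semisimple elements with a common centralizer. The center of that centralizer then contributes its dimension to the growth rate.

We apply this to the number of solutions of \eqref{eq:DS}. The semisimple elements are now characters of a finite torus, and the same mechanism produces the term $\dim Z(L)$ in Theorem \ref{irreducible}. M\"obius inversion is applied to such character sums in \cite{HLRV,KNP,GKNW}. The new point here is that, for arbitrary classes, the part of the sum belonging to each Levi subgroup is nonnegative and can be estimated without computing any character value.

\paragraph{Plan of the paper.}
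Section \ref{prelim} collects the facts we need. Section \ref{finite} states the main existence result, Proposition \ref{existence}, and turns it into a counting problem. Section \ref{characters} proves it. Section \ref{proofs} derives the theorems with the help of a dimension estimate, Proposition \ref{estimate}, whose proof occupies section \ref{last}.

\section{Preliminaries}\label{prelim}

Fix a Borel subgroup $B=TU$ and let $W$ be the Weyl group. Let $\mathcal L$ be the finite set of Levi subgroups containing $T$, that is, the centralizers of subtori of $T$. For $L\in\mathcal L$ the Weyl group $W_L$ is the pointwise stabilizer of $Z(L)^\circ$ in $W$. So $\mathcal L$ is closed under intersection, and $W_{L\cap M}=W_L\cap W_M$. Put $T_L=T\cap L'$. This is a torus of dimension $r-\dim Z(L)$. If $P=LU_P$ then $P'=L'U_P$ and $T\cap P'=T_L$.

We use three facts from \cite{steinberg}. An element is regular if and only if it lies in only finitely many Borel subgroups. Taking semisimple parts is a bijection from regular classes to semisimple classes. There is a morphism $G\to T/W$ sending each element to the class of its semisimple part.

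\begin{lemma}\label{excess}
Let $H$ be a closed subgroup meeting every $C_i$. Then
$$e(H)=\dim\Omega-\dim G/H-\sum\dim(C_i\cap H).$$
The tuples of $\Omega$ which lie in a conjugate of $H$ form a constructible set of dimension at most $\dim\Omega-e(H)$. For a parabolic $P\ge T$ and $t\in T$ we have $e(P,t)\ge e(P)$.
\end{lemma}

\begin{proof}
The two projections of $\{(x,y)\in C_i\times G/H\mid xy=y\}$ give
$$\dim C_i+\dim (G/H)_{x_i}=\dim G/H+\dim(C_i\cap H).$$
This proves the formula, and the last assertion follows from it. The tuples in question form the image of $\{(x,y)\in\Omega\times G/H\mid x_iy=y\text{ for all }i\}$, which has dimension $\dim G/H+\sum\dim(C_i\cap H)$.
\end{proof}

\begin{lemma}\label{walls}
\begin{enumerate}
\item Let $P\ge T$ be parabolic. Then $\Omega_P(t)$ depends only on the coset $tT_L$, and it is nonempty for at most $|W|^m$ cosets.
\item Let $g$ lie in a parabolic subgroup $Q$ and have semisimple part conjugate to $t\in T$. Then $(g,Q)$ is conjugate to a pair $(g_1,P)$ such that $g_1\in tU_1$ for some Borel subgroup $B_1=TU_1$ of $P$.
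\item A dense constructible subset of $G$ which is stable under conjugation contains a nonempty open subset of $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i). An element of $C_i\cap P$ is congruent modulo $P'$ to an element of $T$ conjugate to its semisimple part. There are at most $|W|$ such elements of $T$. So $\mu$ takes at most $|W|^m$ values on $\Omega\cap P^m$ modulo $P'$.

Part (ii). Take a Borel subgroup of $Q$ containing $g$, and a maximal torus of it containing the semisimple part of $g$. Conjugate this torus to $T$, and then use $W$ to move the semisimple part to $t$.

Part (iii). The interior of the set is stable under conjugation and contains a semisimple element, so it meets $T$.
\end{proof}

From now on reductive groups may be disconnected. For a cocharacter $\lambda$ of a reductive group $H$, let $P_\lambda$ be the group of those $h\in H$ for which $\lim_{a\to0}\lambda(a)h\lambda(a)^{-1}$ exists. Then $P_\lambda=L_\lambda U_\lambda$, where $L_\lambda$ is the centralizer of $\lambda$ and $U_\lambda$ is the unipotent radical. The limit is the projection to $L_\lambda$. The group $P_\lambda^\circ$ is parabolic in $H^\circ$, and $\dim H=\dim L_\lambda+2\dim U_\lambda$. Also, $P_\lambda=H$ if and only if $\lambda$ is central in $H$.

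We write $H^m\git H$ for the affine quotient by simultaneous conjugation, and $\kappa:G^m\to G^m\git G$ for the quotient map of $G$. The next theorem collects published results, all valid in every characteristic.

\begin{theorem}\label{cited}
Let $H$ be a closed reductive subgroup of $G$.
\begin{enumerate}
\item {\rm(Guralnick \cite{guralnick})} A conjugacy class of $G$ meets $H$ in finitely many $H^\circ$-classes.
\item {\rm(Lusztig \cite[1.2]{lusztig1}, \cite[\S4]{lusztig2})} Let $D$ be an $H^\circ$-class in $H$, and $E$ an $L_\lambda^\circ$-class in $L_\lambda$. Then $\dim(D\cap EU_\lambda)\le\frac12(\dim D+\dim E)$.
\item {\rm(Martin \cite[Theorem 1.1]{martin})} The morphism $H^m\git H\to G^m\git G$ is finite.
\end{enumerate}
\end{theorem}

The closure of a class of $G$ is a finite union of classes, so (i) applies to closures too.

\begin{lemma}\label{stable}
\begin{enumerate}
\item Let $H$ be reductive, and suppose that $y\in H^m$ lies in $P_\lambda^m$ only for central $\lambda$. Then the fiber of $H^m\to H^m\git H$ through $y$ is the orbit of $y$.
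\item If $\Omega$ contains an irreducible tuple then $\dim\overline{\kappa(\Omega)}\le\dim\Omega-\dim G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i). Let $y'$ be in the fiber. By the Hilbert--Mumford theorem \cite[1.4]{kempf}, there is a $\lambda$ for which $\lim_{a\to0}\lambda(a)\cdot y'$ exists and lies in the unique closed orbit of the fiber. When $y'=y$ the cocharacter must be central, so the closed orbit is that of $y$. For general $y'$, the limit is a conjugate of $y$ centralized by $\lambda$. Again $\lambda$ is central, and so $y'$ equals this conjugate.

Part (ii). Let $K$ be the connected centralizer of an irreducible tuple. It contains no nontrivial torus, so it is unipotent. The normalizer of a nontrivial connected unipotent subgroup lies in a proper parabolic \cite[30.3]{humphreys}, so $K=1$. Hence the tuples in a dense open subset of $\Omega$ have orbits of dimension $\dim G$. Since $\kappa$ is constant on orbits, the bound follows.
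\end{proof}

\section{Reduction to Finite Groups}\label{finite}

All our existence statements rest on the following.

\begin{prop}\label{existence}
Suppose that $e(P)>0$ for every proper parabolic subgroup $P$, and let $t\in T$.
\begin{enumerate}
\item There is an $x\in\Omega$ with $\mu(x)\in tU$.
\item If $e(P,t)>\dim Z(L)$ for every proper parabolic $P\ge T$, then $x$ can be chosen irreducible and with $\mu(x)$ regular.
\end{enumerate}
\end{prop}

\begin{lemma}\label{transfer}
It suffices to prove Proposition \ref{existence} for the fields $k=\overline\F_p$.
\end{lemma}

\begin{proof}
Fix $m$ and the root datum. The groups $G$, $T$ and $U$, and the finitely many groups $P$ and $P'$ with $P\ge T$, are the $k$-points of affine group schemes over $\mathbb Z$. The sets $C_i$, $C_i\cap P$ and $\Omega_P(t)$, and the centralizer of an element, are defined by formulas in the language of rings, with $t$ and elements of $G$ as parameters. Irreducibility says that no conjugate of the tuple lies in one of the proper $P\ge T$, so it is definable as well.

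In the theory of algebraically closed fields, the dimension of a definable set is a definable function of its parameters. By Lemma \ref{excess}, the proposition for all choices of classes and of $t$ is therefore a single first order sentence. A sentence which holds in every $\overline\F_p$ holds in every algebraically closed field, by completeness in each characteristic and the compactness theorem.
\end{proof}

\paragraph{Conventions.}
Until the end of section \ref{characters} let $k=\overline\F_p$. Choose $q_0$ so that $G$ and $T$ are split over $\F_{q_0}$ and each $C_i$ contains a rational point. The letter $q$ denotes a power of $q_0$, and $V(q)$ is the set of $\F_q$-points of a variety $V$. We may replace $q_0$ by a power of itself finitely many times. In this way any given points, and the components of any given varieties, become defined over $\F_{q_0}$. For such a variety $V\ne\emptyset$, the Lang--Weil estimate \cite{LW} shows that $|V(q)|/q^{\dim V}$ stays between two positive constants for large $q$.

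Let $P$ be parabolic, $B_1=TU_1$ a Borel subgroup of $P$, and $t\in T$. Put
$$Y(P,B_1,t)=\{(x,gB_1)\in(\Omega\cap P^m)\times P/B_1\mid g^{-1}\mu(x)g\in tU_1\}.$$
For $t\in T(q)$ define
\begin{equation}\label{eq:N}
N_L(t)=\frac{|G(q):P(q)|\;|Y(P,B_1,t)(q)|}{|\Omega(q)|}.
\end{equation}
Lemma \ref{fourier} will show that this depends on $P$ and $B_1$ only through $L$. If $(x,gB_1)\in Y(P,B_1,t)$ then $x\in\Omega_P(t)$. By Lemma \ref{walls}(i), the function $N_L$ is therefore supported on at most $|W|^m$ cosets of $T_L(q)$.

\section{Character Theory and the Existence of Solutions}\label{characters}

\paragraph{Strategy.}
We will write $N_G$ as a sum of functions $n_L$, one for each $L\in\mathcal L$, where $n_L$ is invariant under a subgroup of bounded index in $T_L(q)$. This invariance lets us compute $n_L(t)$ at a point in general position, where it counts solutions in $L$.

Write $R_M^L$ for Harish-Chandra induction from $M(q)$ to $L(q)$. It is transitive and does not depend on the parabolic subgroup used to define it. If $\theta$ is a linear character of $T(q)$ with stabilizer $W_\theta$, then the Mackey formula gives $\langle R_T^L\theta,R_T^L\theta\rangle=|W_L\cap W_\theta|$. See \cite[Chapters 4--6]{DM} for these facts.

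For a character $\chi$ of $G(q)$, irreducible or not, let $\chi(C_i)$ be its average on $C_i(q)$, and put
$$\beta(\chi)=\chi(1)\prod_{i=1}^m\frac{\chi(C_i)}{\chi(1)}.$$
For a function $f$ on $T(q)$ put $\hat f(\theta)=\sum_t f(t)\theta(t)$.

\begin{lemma}\label{fourier}
We have
$$\hat N_L(\theta)=\sum_{\psi\in\Irr L(q)}\langle\psi,R_T^L\theta\rangle\,\beta(R_L^G\psi).$$
In particular $N_L$ depends only on $L$. If $M\le L$ are in $\mathcal L$ and $W_L\cap W_\theta\le W_M$, then $\hat N_M(\theta)=\hat N_L(\theta)$.
\end{lemma}

\begin{proof}
Let $a=|G(q):P(q)|$, and regard characters of $L(q)$ as characters of $P(q)$. The formula for an induced character gives
$$\hat N_L(\theta)=\frac a{|\Omega(q)|}\sum_{x\in(\Omega\cap P^m)(q)}(R_T^L\theta)(\mu(x)).$$
Let $\psi\in\Irr L(q)$ and $\chi=R_L^G\psi$, so that $\chi(1)=a\psi(1)$. The sum of the elements of $(C_i\cap P)(q)$ is central in the group algebra of $P(q)$. By Frobenius reciprocity, it acts in the representation $\psi$ as the scalar
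$$\frac1{\psi(1)}\sum_{g\in(C_i\cap P)(q)}\psi(g)=|C_i(q)|\,\frac{\chi(C_i)}{\chi(1)}.$$
Multiplying these scalars and taking the trace shows that
$$\frac a{|\Omega(q)|}\sum_x\psi(\mu(x))=\beta(\chi).$$
This proves the formula.

For the last assertion write $R_T^M\theta=\sum a_j\psi_j$, with the $\psi_j$ distinct and irreducible and with $a_j>0$. Then $R_T^L\theta=\sum a_jR_M^L\psi_j$. By hypothesis the two characters have the same norm $\sum a_j^2$. So the $R_M^L\psi_j$ are distinct and irreducible, and both $\hat N_M(\theta)$ and $\hat N_L(\theta)$ equal $\sum a_j\beta(R_M^G\psi_j)$.
\end{proof}

Define functions $n_L$ on $T(q)$ recursively by
\begin{equation}\label{eq:n}
N_L=\sum_{M\in\mathcal L,\ M\le L}n_M .
\end{equation}

\begin{lemma}\label{invariance}
We have $n_L(ts^{|W|})=n_L(t)$ for all $t\in T(q)$ and $s\in T_L(q)$.
\end{lemma}

\begin{proof}
By Fourier inversion it is enough to show that $\theta(s)^{|W|}=1$ whenever $\hat n_L(\theta)\neq0$. Fix such a $\theta$ and put $\Gamma=W_L\cap W_\theta$.

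Suppose that $\Gamma\le W_K$ for some $K\in\mathcal L$ with $K<L$. For each $M\le L$ we then have $W_M\cap W_\theta\le W_{M\cap K}$. Lemma \ref{fourier} gives
$$\hat N_M(\theta)=\hat N_{M\cap K}(\theta)=\sum_{J\le M,\ J\le K}\hat n_J(\theta).$$
The triangular system \eqref{eq:n} has a unique solution, so $\hat n_J(\theta)=0$ for every $J\le L$ not contained in $K$. Taking $J=L$ gives a contradiction.

Now let $S$ be the image of the homomorphism $T_L\to T_L$ given by $s\mapsto\prod_{w\in\Gamma}w(s)$. It is a torus fixed pointwise by $\Gamma$, so $\Gamma$ lies in the Weyl group of $C_L(S)$. By the previous paragraph $S$ is central in $L$. As $S\le L'$, it is trivial. Hence $\theta(s)^{|\Gamma|}=\theta\bigl(\prod_{w\in\Gamma}w(s)\bigr)=1$.
\end{proof}

\begin{lemma}\label{bound}
There is a constant $c$ such that, for all large $q$, all parabolic $P\ge T$ and all $t\in T(q)$,
$$0\ \le\ n_L(t)\ \le\ c\,q^{\,\dim Z(L)-e(P,t)-r}.$$
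The right side is read as $0$ if $e(P,t)=\infty$.
\end{lemma}

\begin{proof}
Let $d=\dim T_L=r-\dim Z(L)$. The set $\{ts^{|W|}\mid s\in T_L(q)\}$ has at least $(q-1)^d/|W|^r$ elements. Remove from it the points at which some $N_M$ with $M<L$ is nonzero, and the points killed by a root of $L$. Call the remaining set $A$.

If $L=T$, nothing is removed. Otherwise $O(q^{d-1})$ points are removed, uniformly in $t$. Indeed, $N_M$ is supported on at most $|W|^m$ cosets of $T_M(q)$, where $\dim T_M<d$, and no root of $L$ is trivial on $T_L$. Thus $|A|\ge c_1q^d$ for large $q$, with $c_1>0$ independent of $t$.

Let $s\in A$. Then $n_M(s)=0$ for all $M<L$, and so $N_L(s)=n_L(s)=n_L(t)$ by Lemma \ref{invariance}. This shows that $n_L(t)\ge0$.

If $(x,gB_1)\in Y(P,B_1,s)$, then $x\in\Omega_P(t)$ and the image of $\mu(x)$ in $L$ is regular semisimple. So a given $x$ occurs with at most $|W|$ cosets $gB_1$, and the pair $(x,gB_1)$ determines $s$. Therefore
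$$|A|\,n_L(t)=\sum_{s\in A}N_L(s)\le|W|\,\frac{|G(q):P(q)|\;|\Omega_P(t)(q)|}{|\Omega(q)|}.$$
Only finitely many varieties $\Omega_P(t)$ occur, by Lemma \ref{walls}(i). So the right side is at most $c_2q^{-e(P,t)}$, with $c_2$ independent of $t$. Dividing by $|A|$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{existence}]
Part (i). Let $\Theta$ be the set of $s\in T$ such that $\mu(\Omega)$ meets $sU$. If $N_G(s)>0$ then $s\in\Theta$. We show first that $\Theta$ is dense in $T$.

The variety $\widetilde\Omega=\{(x,gB)\in\Omega\times G/B\mid g^{-1}\mu(x)g\in B\}$ maps onto $\Omega$. So
$$\sum_{s\in T(q)}N_G(s)=|\widetilde\Omega(q)|/|\Omega(q)|$$
is bounded below by a positive constant for large $q$. For $L\ne G$ we have $e(P,s)\ge e(P)\ge1$. By Lemmas \ref{walls}(i) and \ref{bound}, the function $n_L$ is then nonzero at $O(q^{\dim T_L})$ points, and its values are $O(q^{-1-\dim T_L})$. Hence $\sum_s n_L(s)=O(q^{-1})$.

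It follows from \eqref{eq:n} that $n_G$ takes a positive value for each large $q$. By Lemma \ref{invariance} it is positive at $(q-1)^r/|W|^r$ points or more. These points lie in $\Theta$, because $N_G\ge n_G$ by Lemma \ref{bound}. A proper closed subset of $T$ has $O(q^{r-1})$ rational points, so $\Theta$ is dense.

Now let $t\in T$ be given. By density and Lemma \ref{walls}(i), there is a $t_1\in\Theta$ with $\Omega_P(t_1)=\emptyset$ for every proper $P\ge T$. Choose $x\in\Omega$ with $\mu(x)\in t_1U$, and $s\in T$ with $t=t_1s^{|W|}$. Enlarge $q_0$ so that $t_1$, $s$ and $x$ are rational. For large $q$ we obtain
$$N_G(t)\ \ge\ n_G(t)\ =\ n_G(t_1)\ =\ N_G(t_1)\ >\ 0 .$$
Thus $t\in\Theta$.

Part (ii). We have $e(G,t)=0$. By Lemma \ref{bound} and the hypothesis, $n_G(t)=O(q^{-r})$ and $n_L(t)=O(q^{-r-1})$ for $L\ne G$. By \eqref{eq:n} the same bounds hold for $N_G(t)$ and $N_L(t)$. Put $\delta=\dim\Omega-r$. From \eqref{eq:N} and the Lang--Weil estimate we get, for all choices of $B_1$ and all $P\ne G$,
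\begin{equation}\label{eq:dims}
\dim Y(G,B_1,t)\le\delta,\qquad \dim G/P+\dim Y(P,B_1,t)<\delta .
\end{equation}

Let $F$ be the fiber of $\Omega\to G\to T/W$ over the class of $t$. It is nonempty by part (i), so $\dim F\ge\delta$.

By Lemma \ref{walls}(ii), each reducible tuple in $F$ is conjugate to a tuple in the projection to $\Omega$ of some $Y(P,B_1,t)$ with $P\ne G$. This projection is stable under $P$. So the second inequality of \eqref{eq:dims} shows that the reducible tuples in $F$ form a set of dimension less than $\delta$.

If $x\in F$ and $\mu(x)$ is not regular, then $\mu(x)$ lies in infinitely many Borel subgroups. Applying Lemma \ref{walls}(ii) to each of them, we see that some $Y(G,B_1,t)$ has an infinite fiber over $x$. By the first inequality of \eqref{eq:dims}, these tuples also form a set of dimension less than $\delta$.

Hence $F$ contains an irreducible tuple with regular product. A conjugate of it has product in $tU$, since the unipotent part of the product can be moved into $U$ by the connected centralizer of $t$.
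\end{proof}

\section{Proofs of Theorems \ref{density}, \ref{eigenvalues}, \ref{irreducible} and \ref{generation}}\label{proofs}

The field $k$ is again arbitrary. The necessity of our inequalities comes from the next proposition, which is proved in section \ref{last}.

\begin{prop}\label{estimate}
Let $H$ be a closed reductive subgroup of $G$, and let $D_1,\dots,D_m$ be $H^\circ$-classes in $H$. Then
$$\dim\kappa(\overline{D_1}\times\dots\times\overline{D_m})\ \ge\ \sum\dim D_i-\dim H+\dim Z(H).$$
\end{prop}

\begin{proof}[Proof of the Density Criterion]
Let $(*)$ be the condition that $e(P)>0$ for every proper parabolic $P$. Clearly $(*)$ implies (iii), and (iii) implies (ii) by Lemma \ref{excess}. Also $(*)$ implies (v) by Proposition \ref{existence}(i). Next, (v) implies (i) because the regular semisimple elements are dense. It remains to prove that (i) $\Rightarrow$ (ii) $\Rightarrow$ (iv) $\Rightarrow(*)$.

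Assume (i). By parts (i) and (iii) of Lemma \ref{walls}, there is an $x\in\Omega$ such that $t=\mu(x)$ lies in $T$ and $\Omega_P(t)=\emptyset$ for all proper $P\ge T$. By part (ii) of that lemma, $x$ is irreducible.

Assume (ii), and let $L\ne G$ be a Levi subgroup. The set $\overline{C_i}\cap L$ is nonempty, since $\overline{C_i}$ contains a semisimple class. By Theorem \ref{cited}(i) it contains an $L$-class $D_i$ of the same dimension. Proposition \ref{estimate} and Lemma \ref{stable}(ii) give
$$\sum\dim(\overline{C_i}\cap L)-\dim L+\dim Z(L)\ \le\ \dim\overline{\kappa(\Omega)}\ \le\ \dim\Omega-\dim G .$$
Since $\dim Z(L)>0$, this proves (iv).

Assume (iv), and let $P=LU_P$ be proper. The projection $P\to L$ is a limit of conjugations, so it maps $C_i\cap P$ into $\overline{C_i}\cap L$. Parts (i) and (ii) of Theorem \ref{cited} give $2\dim(C_i\cap P)\le\dim C_i+\dim(\overline{C_i}\cap L)$. By Lemma \ref{excess},
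$$2e(P)\ \ge\ \sum\bigl(\dim C_i-\dim(\overline{C_i}\cap L)\bigr)-(\dim G-\dim L)\ >\ 0.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{eigenvalues}]
Each class $D_i$ of a Levi subgroup $L$ has the form $s_iE_i$, where $s_i\in Z(L)$ and $E_i$ is a class of $L'$. The groups $L$ and $L'$ have the same flag varieties, and $s_i$ acts trivially on them. So condition (iii) says that $E_1,\dots,E_m$ satisfy the Density Criterion in $L'$.

Suppose that $\mu(x)$ has semisimple part $t$, and let $P$ be minimal among the parabolic subgroups containing all the $x_i$. By Lemma \ref{walls}(ii) we may assume that $P\ge T$ and $\mu(x)\in tP'$. Let $D_i$ be the class of the image of $x_i$ in $L$. Then (i) and (ii) hold. By minimality, the image of $x$ lies in no proper parabolic subgroup of $L$. So (iii) follows from Theorem \ref{density} for $L'$.

Conversely, assume (i)--(iii). Then $t\in s_1\cdots s_mT_L$. By Theorem \ref{density}(v) for $L'$, there are $d_i\in D_i$ whose product has semisimple part $t$. The image of $C_i\cap P$ in $L$ is stable under conjugation and meets $D_i$, so $d_i$ lifts to some $x_i\in C_i\cap P$. An element of $P$ and its image in $L$ have conjugate semisimple parts. Hence a conjugate of $\mu(x)$ has semisimple part $t$.
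\end{proof}

\begin{proof}[Proof of Theorem \ref{irreducible} and Corollary \ref{simpson}]
A solution of \eqref{eq:DS} is irreducible exactly when $(x_1,\dots,x_m)$ is. So the inequalities are necessary by Theorem \ref{density}. If they hold, then so does $(*)$. Proposition \ref{existence}(ii) then gives an irreducible $x\in\Omega$ such that $\mu(x)$ is regular with semisimple part conjugate to $t$. Thus $\mu(x)\in C_0^{-1}$, which proves the theorem.

For the corollary, let $P\ge T$ be a proper parabolic and $B_1=TU_1$ a Borel subgroup of $P$. The class $C_0^{-1}$ meets $tU_1\subseteq tP'$. Genericity therefore forces $\Omega_P(t)=\emptyset$, so the theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generation}]
A closed subgroup $H\ge T$ is generated by $N_H(T)$ and the root groups it contains, so there are finitely many such $H$. A maximal closed subgroup is parabolic or reductive \cite[30.4]{humphreys}. Thus (ii) implies (iii).

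Assume (iii). Let $\Omega_0$ be the set of tuples in $\Omega$ which lie in no proper closed subgroup of maximal rank. By Lemma \ref{excess} it is constructible and dense. The map $\mu$ is dominant by Theorem \ref{density}, so $\mu(\Omega_0)$ contains a nonempty open subset of $T$ by Lemma \ref{walls}(iii).

The hypothesis on $k$ implies that $k^\times$ has infinite rank. So some $t\in T$ generates a dense subgroup of $T$. The nonzero powers of $t$ have the same property and are dense in $T$. One of them therefore equals $\mu(x)$ for some $x\in\Omega_0$. The closed subgroup generated by $x$ contains $T$, so it is $G$. This proves (i).

Assume (i), and let $x\in\Omega$ generate a dense subgroup. Then $x$ is irreducible, so $(*)$ holds. Let $H\ne G$ be reductive. We may assume that $H$ meets every $C_i$, and we choose $H^\circ$-classes $D_i\subseteq C_i\cap H$ with $\dim D_i=\dim(C_i\cap H)$.

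The set $\kappa(H^m)$ is closed by Theorem \ref{cited}(iii). It does not contain $\kappa(x)$, because the fiber of $\kappa$ through $x$ consists of conjugates of $x$ by Lemma \ref{stable}(i). So it meets the irreducible variety $\overline{\kappa(\Omega)}$ in a proper closed subset. Proposition \ref{estimate} and Lemma \ref{stable}(ii) now give
$$\sum\dim(C_i\cap H)-\dim H\ <\ \dim\overline{\kappa(\Omega)}\ \le\ \dim\Omega-\dim G .$$
By Lemma \ref{excess} this says that $e(H)>0$.
\end{proof}

As an illustration, let $G=G_2$ and let the $C_i$ be nontrivial. Then the conditions of Theorem \ref{density} hold exactly when $\sum\dim C_i\ge16$. Indeed, if they hold then $\kappa(\Omega)$ maps onto $T/W$, so $\dim\Omega\ge\dim G+r=16$ by Lemma \ref{stable}(ii). Conversely, suppose that $\sum\dim C_i\ge16$. Then $m\ge2$, and condition (iv) is clear for $L=T$. For the other proper Levi subgroups we have $\dim L=4$ and $\dim(\overline{C_i}\cap L)\le2$, so it suffices that $\sum(\dim C_i-2)>10$. This is immediate for $m=2$, and for $m\ge3$ it follows from $\dim C_i\ge6$.

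\section{Proof of Proposition \ref{estimate}}\label{last}

We use induction on $\dim H$. Each $D_i$ lies in a single coset of $H^\circ$. Replacing $H$ by the group generated by $H^\circ$ and the $D_i$ does not change $\dim H$ and does not decrease $\dim Z(H)$. So we may assume that the entries of each tuple in the irreducible variety $D=D_1\times\dots\times D_m$ generate $H/H^\circ$. There are two cases.

Suppose first that some $y\in D$ lies in $P_\lambda^m$ only for central $\lambda$. By Lemma \ref{stable}(i), the fiber of $D\to H^m\git H$ through $y$ lies in one $H$-orbit. Its dimension is therefore at most $\dim H-\dim Z(H)$. So the image of $D$ in $H^m\git H$ has dimension at least $\dim D-\dim H+\dim Z(H)$. By Theorem \ref{cited}(iii) the same is true of $\kappa(D)$, as required.

Suppose now that every tuple in $D$ lies in $P_\lambda^m$ for some $P_\lambda\ne H$. Such a $P_\lambda$ meets every component of $H$, so $P_\lambda^\circ\neq H^\circ$ and $\dim L_\lambda<\dim H$. The group $P_\lambda$ lies between the parabolic subgroup $P_\lambda^\circ$ of $H^\circ$ and its normalizer in $H$. So there are finitely many of these groups up to $H^\circ$-conjugacy, and we fix one $\lambda$ for each class.

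The projection to $L_\lambda$ maps $D_i\cap P_\lambda$ into $\overline{D_i}\cap L_\lambda$, which is a finite union of $L_\lambda^\circ$-classes by Theorem \ref{cited}(i). Since $D$ is irreducible, we can choose $\lambda$ and $L_\lambda^\circ$-classes $E_i\subseteq\overline{D_i}\cap L_\lambda$ such that the $H^\circ$-conjugates of $\prod(D_i\cap E_iU_\lambda)$ cover a dense subset of $D$. This product is stable under $P_\lambda^\circ$, which has codimension $\dim U_\lambda$ in $H^\circ$. Theorem \ref{cited}(ii) gives
$$\sum\dim D_i\ \le\ \dim U_\lambda+\frac12\sum(\dim D_i+\dim E_i).$$
As $2\dim U_\lambda=\dim H-\dim L_\lambda$, this is the inequality
$$\sum\dim D_i-\dim H\ \le\ \sum\dim E_i-\dim L_\lambda .$$
Finally, $Z(H)\le Z(L_\lambda)$ and $\overline{E_i}\subseteq\overline{D_i}$. The proposition for $H$ and the $D_i$ therefore follows from the proposition for $L_\lambda$ and the $E_i$, which holds by induction. \qed

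\begin{thebibliography}{99}

\bibitem{burness} T. C. Burness, On the topological generation of exceptional groups by unipotent elements, \emph{Transform. Groups}.

\bibitem{BGG1} T. C. Burness, S. Gerhardt and R. M. Guralnick, Topological generation of exceptional algebraic groups, \emph{Adv. Math.} 369 (2020), 107177.

\bibitem{BGG2} T. C. Burness, S. Gerhardt and R. M. Guralnick, \emph{Topological generation of simple algebraic groups}, Mem. Eur. Math. Soc., EMS Press.

\bibitem{CB} W. Crawley-Boevey, Indecomposable parabolic bundles and the existence of matrices in prescribed conjugacy class closures with product equal to the identity, \emph{Publ. Math. IH\'ES} 100 (2004), 171--207.

\bibitem{CBH} W. Crawley-Boevey and A. Hubery, The Deligne--Simpson problem, arXiv:2509.11998.

\bibitem{CBS} W. Crawley-Boevey and P. Shaw, Multiplicative preprojective algebras, middle convolution and the Deligne--Simpson problem, \emph{Adv. Math.} 201 (2006), 180--208.

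\bibitem{DM} F. Digne and J. Michel, \emph{Representations of Finite Groups of Lie Type}, Cambridge University Press, 1991.

\bibitem{duckworth} W. E. Duckworth, Infiniteness of double coset collections in algebraic groups, arXiv preprint, 2003.

\bibitem{gerhardt} S. Gerhardt, Topological generation of special linear groups, \emph{J. Algebra}.

\bibitem{GKNW} S. Giannini, M. Kamgarpour, G. Nam and B. Whitbread, Counting points on generic character varieties, arXiv:2409.04735.

\bibitem{gordeev} N. L. Gordeev, Products of conjugacy classes in algebraic groups I, II, \emph{J. Algebra} 173 (1995), 715--779.

\bibitem{guralnick} R. M. Guralnick, Intersections of conjugacy classes and subgroups of algebraic groups, \emph{Proc. Amer. Math. Soc.} 135 (2007), 689--693.

\bibitem{HLRV} T. Hausel, E. Letellier and F. Rodriguez-Villegas, Arithmetic harmonic analysis on character and quiver varieties, \emph{Duke Math. J.} 160 (2011), 323--400.

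\bibitem{hennecart} L. Hennecart, The Deligne--Simpson problem via 2-Calabi--Yau categories, arXiv:2604.06991.

\bibitem{humphreys} J. E. Humphreys, \emph{Linear Algebraic Groups}, Springer, 1975.

\bibitem{KNP} M. Kamgarpour, G. Nam and A. Pusk\'as, Arithmetic geometry of character varieties with regular monodromy, 2025.

\bibitem{KW} M. Kamgarpour and B. Whitbread, Counting points on braid varieties and the Deligne--Simpson problem, arXiv:2603.20499.

\bibitem{kempf} G. R. Kempf, Instability in invariant theory, \emph{Ann. of Math.} 108 (1978), 299--316.

\bibitem{kostov} V. P. Kostov, The Deligne--Simpson problem: a survey, \emph{J. Algebra} 281 (2004), 83--108.

\bibitem{LW} S. Lang and A. Weil, Number of points of varieties in finite fields, \emph{Amer. J. Math.} 76 (1954), 819--827.

\bibitem{lusztig1} G. Lusztig, Intersection cohomology complexes on a reductive group, \emph{Invent. Math.} 75 (1984), 205--272.

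\bibitem{lusztig2} G. Lusztig, Character sheaves on disconnected groups I, \emph{Represent. Theory} 7 (2003), 374--403.

\bibitem{martin} B. M. S. Martin, Reductive subgroups of reductive groups in nonzero characteristic, \emph{J. Algebra} 262 (2003), 265--286.

\bibitem{shu} C. Shu, The tame Deligne--Simpson problem, arXiv:2509.11841.

\bibitem{simpson} C. T. Simpson, Products of matrices, \emph{CMS Conf. Proc.} 12 (1992), 157--185.

\bibitem{steinberg} R. Steinberg, Regular elements of semisimple algebraic groups, \emph{Publ. Math. IH\'ES} 25 (1965), 49--80.

\bibitem{su} T. Su, The $P=W$ conjecture for reductive groups, arXiv:2611.39492.

\end{thebibliography}

\end{document}
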